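\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}

\theoremstyle{definition}

\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newtheorem{exmp}{Example}

\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Con}{Con}
\DeclareMathOperator{\Cur}{Cur}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GK}{GKdim}

\newcommand{\g}{\mathfrak g}
\newcommand{\G}{\mathfrak G}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\oo}[1]{\mathbin{{}_{(#1)}}}

\begin{document}

\title{Simple Lie algebras spanned by finitely many local distributions}
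\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify simple Lie algebras spanned by the coefficients of finitely many
mutually local formal distributions in any number of variables. No grading is
assumed, and the conformal algebra generated by the distributions may be
infinite. The infinite-dimensional algebras of this class are those of Cartan
type attached to minimal foliations on smooth affine varieties that are finite
over the space of variables. In one variable, this answers a question of Kac
for spanning families. We also prove that a finitely generated simple Lie
algebra of Gelfand--Kirillov dimension less than $3/2$ which is generated by a
nondegenerate local family is the algebra of vector fields on a smooth affine
curve.
\end{abstract}

\maketitle

\section{Introduction}

The Lie algebras of conformal field theory are usually presented by
generating series subject to the locality condition
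$(z-w)^N[a(z),b(w)]=0$. The theory of conformal algebras \cite{Kac1998} seeks
to derive the structure of an algebra from this condition alone.
D'Andrea and Kac \cite{DK1998} proved that a finite simple Lie conformal
algebra is a current algebra or the Virasoro algebra. The case of several
variables was settled in \cite{BDK2001}.

One may also allow the commutator to be supported on several shifted diagonals
\cite{GK1998,Li2006}. A related approach replaces the affine line with a linear
algebraic group. Kolesnikov \cite{Kol2011} described the finite simple and
semisimple associative conformal algebras over groups whose identity
component is the line. For a noncommutative group, his setting has no Lie
counterpart.

These classification theorems assume that the operator product expansion
closes on a finitely generated module. This may fail even when finitely many
series span the whole algebra, as they do for many Krichever--Novikov algebras
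\cite{KN1987}. In 1997, Kac posed the problem of classifying simple formal
distribution Lie algebras $(\g,F)$ with a finite set of distributions $F$
\cite[Section~4]{Kac1997}. He pointed out that the $\mathbb Z$-graded case
follows from Mathieu's theorem on algebras of finite growth \cite{Mat1992}, and
that there are many examples without a grading.

The definition in \cite{Kac1997} requires only that the coefficients of $F$
generate $\g$. In this generality, the problem includes all finitely generated
simple Lie algebras (Example~\ref{ex:delta}), so some restriction on the size
of $\g$ is needed. We consider two such restrictions: the coefficients of $F$
span $\g$, or $\g$ has small growth.

Our main result is Theorem~\ref{thm:main}. An infinite-dimensional simple Lie
algebra is spanned by finitely many local distributions on an affine variety
$Y$ if and only if it is a general, special, Hamiltonian, or contact algebra of
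a minimal foliation on a smooth affine variety $X$ finite over $Y$. Shifted
diagonals, and even arbitrary finite correspondences, lead to the same four
types. For the punctured line, we obtain the algebras $\Vect X$ of vector
fields on its finite covers. This solves Kac's problem for spanning families.
Twisted current algebras on curves appear when ideals of finite codimension are
allowed (Theorem~\ref{thm:ji}).

For generating families, we prove that a finitely generated simple Lie algebra
of Gelfand--Kirillov dimension less than $3/2$ is isomorphic to $\Vect X$,
unless every distribution of the family takes values in a finite-dimensional
space (Theorem~\ref{thm:growth}). Mathieu \cite{Mat2026} asked whether every
simple Lie algebra of linear growth has this form, and proved it in the presence
of a suitable filtration. Our theorem answers his question for nondegenerate
formal distribution algebras. We do not settle it in general, and we do not
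consider superalgebras.

As in \cite{DK1998,BDK2001}, the local part of the argument is Cartan's
classification. The algebras of Cartan type over commutative rings, their
simplicity, and their relation to subalgebras of finite codimension were
studied by Jordan \cite{Jor1986}, Razmyslov \cite{Raz1994}, and Skryabin
\cite{Skr1993,Skr2008}. For subalgebras of $\Vect X$, see \cite{BI2026}.
What we add is that locality produces a subalgebra of finite codimension,
determines an affine variety, and forces $\g$ to contain the whole
simple algebra of Cartan type.

\section{Preliminaries in formal distributions and linearly compact algebras}

The base field $\Bbbk$ is algebraically closed of characteristic zero.
The letter $\Omega$ stands for an algebraically closed extension of $\Bbbk$,
and $U_\Omega=\Omega\otimes U$.

Let $A$ be a finitely generated commutative algebra, $Y=\Spec A$.
A {\em distribution\/} on $Y$ with values in a Lie algebra $\g$ is a linear map
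$a:A\to\g$. Operators on $A$ act on distributions from the right. In
particular, $(af)(h)=a(fh)$ for $f,h\in A$.
If $A=\Bbbk[t,t^{-1}]$ then $a$ is the same as the series
$a(z)=\sum_n a(t^n)z^{-n-1}$. A family of distributions {\em spans\/}
(or {\em generates}) $\g$ if the values of its members do.

\begin{defn}\label{defn:local}
A pair of distributions $a,b$ is {\em quasi-local\/} if the map
$f\otimes h\mapsto[a(f),b(h)]$ vanishes on an ideal $Q\subseteq A\otimes A$
such that $(A\otimes A)/Q$ is a finite module over each of $A\otimes1$ and
$1\otimes A$. The pair is {\em local\/} if $Q$ can be chosen to be a power of
the ideal of the diagonal. A family is (quasi-)local if all its pairs are.
\end{defn}

For example, $Q$ may be a product of the ideals of graphs of automorphisms
of~$Y$. Thus the definition covers the $\Gamma$-local distributions of
\cite{GK1998}. The term is borrowed from \cite{Li2006}, where the finiteness
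condition is not imposed.

\begin{exmp}\label{ex:delta}
For any Lie algebra $\g$, the distributions $f\mapsto f(1)\xi$, $\xi\in\g$, on
the punctured line form a local family.
\end{exmp}

\begin{exmp}\label{ex:curve}
Let $X$ be a smooth affine curve, $\Vect X=\Der\Bbbk[X]$, and let
$t:X\to\mathbb A^1\setminus\{0\}$ be a finite morphism. Since
\[
[t^m\xi,t^n\eta]=t^{m+n}[\xi,\eta]+(n-m)t^{m+n-1}\xi(t)\eta,
\]
the series $\sum_n t^n\xi\,z^{-n-1}$, $\xi\in\Vect X$, form a local family.
Finitely many of them span $\Vect X$.
\end{exmp}

For a local pair on the punctured line, there is a finite expansion
\begin{equation}\label{eq:ope}
[a(f),b(h)]=\sum_{j\ge0}\frac1{j!}(a\oo{j}b)(f^{(j)}h).
\end{equation}
By Dong's lemma \cite{Kac1998}, the closure $\Con(\g,F)$ of a local family $F$
under linear combinations, $d/dz$, and the products $a\oo{j}b$ is again local.
It is the conformal algebra of $(\g,F)$. Following \cite{Kac1997}, an ideal
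$I\subseteq\g$ is {\em irregular\/} if no nonzero member of $\Con(\g,F)$ takes
all its values in $I$. The pairs $(\g,F)$ and $(\g/I,F)$ are then called
{\em equivalent}. The pair $(\g,F)$ is {\em simple\/} if $\g$ is not abelian and
all its proper ideals are irregular.

We use the following properties of linearly compact spaces \cite{Gui1968}.
Continuous linear maps send closed subspaces to closed subspaces, and commute
with intersections of decreasing sequences of them. If such a sequence has
zero intersection then it eventually lies in any given open subspace.

Let $\mathsf W_m$ be the Lie algebra of continuous derivations of
$\Omega[[u_1,\dots,u_m]]$. Its subalgebras $\mathsf S_m$ ($m\ge3$),
$\mathsf H_m$ ($m$ even), and $\mathsf K_m$ ($m\ge3$ odd) preserve a volume
form, a symplectic form, and a contact distribution, respectively. We call
these four series the {\em formal Cartan algebras}.

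\begin{thm}[{\cite{Car1909,Gui1970}, see also \cite[Section~1]{Kac2000}}]
\label{thm:cartan}
Let $L$ be an infinite-dimensional linearly compact Lie algebra over $\Omega$
with a maximal open subalgebra that contains no nonzero ideals. If $[L,L]$ is
dense in $L$ then $L$ is a formal Cartan algebra. Each formal Cartan algebra is
simple, and the vector fields vanishing at the origin form its only maximal
open subalgebra.
\end{thm}

Denote this subalgebra by $L_0$. For a finite-dimensional simple $L$, set
$L_0=0$. In both cases, $L_0$ is its own normalizer. Note also that the linear
parts of the elements of $L_0\subset\mathsf W_m$ have no common kernel, and the
centralizer of $L$ in $\mathsf W_m$ is zero.

For a subalgebra $\q$ of a Lie algebra $\mathfrak h$, put $\q_0=\q$ and
\[
\q_{j+1}=\{\xi\in\q_j\mid[\xi,\mathfrak h]\subseteq\q_j\}.
\]
These are subalgebras, of finite codimension if $\q$ is.
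In a formal Cartan algebra, $L_j$ consists of the fields with zero $j$-jet.

\begin{defn}
A {\em realization\/} of $\g$ over $\Omega$ is a homomorphism
$\theta:\g_\Omega\to L$ with dense image, where $L$ is a finite-dimensional
simple algebra or a formal Cartan algebra. Its {\em isotropy subalgebra\/} is
$\p=\theta^{-1}(L_0)$.
\end{defn}

By density, $\p_j=\theta^{-1}(L_j)$ for all $j$.

\begin{lem}\label{lem:exist}
Suppose $\g=[\g,\g]$, and $\mathfrak r\subset\g_\Omega$ is a proper subalgebra
of finite codimension. Then $\g$ has a realization over $\Omega$ with
$\p\supseteq\mathfrak r_j$ for some $j$.
\end{lem}

\begin{proof}
Choose a maximal subalgebra $\q\supseteq\mathfrak r$ and consider
$\varprojlim\g_\Omega/\q_j$. If this algebra is infinite-dimensional, apply
Theorem~\ref{thm:cartan}. Otherwise it is perfect and nonzero, so it has a
simple quotient.
\end{proof}

\begin{lem}\label{lem:goursat}
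If realizations $\theta^i:\g_\Omega\to L^i$, $i=1,\dots,s$, have pairwise
distinct isotropy subalgebras then the image of $\g_\Omega$ is dense in
$L^1\times\dots\times L^s$.
\end{lem}

\begin{proof}
By induction, the closure of the image projects onto $\prod_{i<s}L^i$. It also
projects onto $L^s$, so it meets $L^s$ in an ideal. If this ideal is zero then
the closure is the graph of a continuous surjection
$\prod_{i<s}L^i\to L^s$. Such a map factors through an isomorphism
$L^i\to L^s$, which sends $L^i_0$ to $L^s_0$. Then $\theta^i$ and $\theta^s$
have the same isotropy subalgebra, a contradiction.
\end{proof}

\section{Lie algebras of Cartan type on affine varieties}\label{sec:cartan}

Let $R$ be a finitely generated domain with field of fractions $K$, and let
$X=\Spec R$. For $\Delta\subseteq\Der R$, we say $R$ is {\em $\Delta$-simple\/}
if its only $\Delta$-invariant ideals are $0$ and $R$. The next lemma is
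standard.

\begin{lem}\label{lem:proj}
Suppose $R$ is $\Delta$-simple, and every $\xi\in\Delta$ acts on a finitely
generated $R$-module $N$ so that $\xi(fn)=\xi(f)n+f\xi(n)$. Then $N$ is
projective.
\end{lem}

\begin{proof}
If $\varepsilon^2=0$ then $1+\varepsilon\xi$ is an automorphism of the pair
$(R[\varepsilon],N[\varepsilon])$. Hence the Fitting ideals of $N$ are
invariant, and each of them is $0$ or $R$.
\end{proof}

A {\em minimal foliation\/} on $X$ is a nonzero $R$-submodule
$T\subseteq\Der R$ such that $[T,T]\subseteq T$ and $R$ is $T$-simple.
Apply Lemma~\ref{lem:proj} to the module of K\"ahler differentials and to
$(\Der R)/T$. It shows that $X$ is smooth and $T$ is a direct summand of
$\Der R$. Let $m$ be the rank of $T$.

\begin{defn}
A {\em Cartan structure\/} on $T$ and its algebra $\G\subseteq T$ are given by
one of the following.
\begin{itemize}
\item[(W)] No additional data; $\G=T$.
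\item[(S)] For $m\ge3$, a linear map $\dv:T\to R$ with
$\dv(f\xi)=f\dv\xi+\xi(f)$ and $\dv[\xi,\eta]=\xi(\dv\eta)-\eta(\dv\xi)$;
$\G=\ker\dv$.
\item[(H)] An invertible $R$-module $P$ with a flat $T$-connection and a closed
nondegenerate form $\omega:\Lambda^2T\to P$; $\G$ consists of the fields
preserving $\omega$.
\item[(K)] For $m\ge3$, a direct summand $T_0\subset T$ of corank one such that
the bracket $\Lambda^2T_0\to T/T_0$ is nondegenerate;
$\G=\{\xi\mid[\xi,T_0]\subseteq T_0\}$.
\end{itemize}
The second derived algebra $\G''$ is called a {\em Lie algebra of Cartan type
on~$X$}.
\end{defn}

\begin{exmp}\label{ex:dimone}
If $\dim X=1$ then $\G=T=\Vect X$. Here
$[\xi,f\eta]-[f\xi,\eta]=2\xi(f)\eta$, and the functions $\xi(f)$ generate the
unit ideal. Hence $\G''=\Vect X$.
\end{exmp}

In each case, there is a standard differential operator $\rho:N\to\G$ of order
at most one, defined on an $R$-module $N$. In type (W), it is the identity of
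$T$. In type (S), $N=\Lambda^2T$ and
$\rho(\xi\wedge\eta)=[\xi,\eta]+(\dv\xi)\eta-(\dv\eta)\xi$. In type (H), $N=P$
and $\omega(\rho(p),\xi)=\xi p$. In type (K), $\rho$ is the inverse of the
bijection $\G\to T/T_0$. We have
\begin{equation}\label{eq:rho}
[\G,\G]\subseteq\rho(N),\qquad R\G=T.
\end{equation}
Indeed, for $\xi,\eta\in\G$ the commutator $[\xi,\eta]$ equals
$\rho(\xi\wedge\eta)$ in type (S) and $\rho(\omega(\eta,\xi))$ in type (H).
The elements $\rho(fn)-f\rho(n)$ span $T$ in these two types, and $T_0$ in
type~(K).

Let $\Omega\supseteq K$, and let $\mathcal O$ be the completion of $R_\Omega$
at the kernel of the multiplication map $R_\Omega\to\Omega$. By the formal
Frobenius theorem, $\mathcal O=\Omega[[u,v]]$ for tuples of variables $u$, $v$
such that $\mathcal OT$ is spanned by $\partial/\partial u_1,\dots,
\partial/\partial u_m$. Restriction to the {\em generic leaf\/} $v=0$ embeds
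$T$ into $\mathsf W_m$. By the formal Poincar\'e and Darboux lemmas, the
stabilizer of the restricted Cartan structure is a formal Cartan algebra $L$,
and the formal version of $\rho$ maps onto $L$. Call a subalgebra
$\fa\subseteq\G$ {\em dense\/} if its $\Omega$-span is dense in $L$. Thus $\G$
is dense. A nonzero ideal of a dense subalgebra is dense, and a dense
subalgebra has zero centralizer in $T$.

We also need a filtration of differential operators. Let $D^0$ be the ring of
operators on $K$ generated by $K$ and $KT$. Complete a basis of $KT$ to a basis
of $\Der K$ by $\partial_1,\dots,\partial_s$. Every $c\in\Diff(K,KT)$ is
uniquely a sum
\begin{equation}\label{eq:transv}
c=\sum_\alpha c_\alpha\partial^\alpha,\qquad c_\alpha\in KT\otimes_KD^0.
\end{equation}
The largest $|\alpha|$ that occurs is the {\em transversal order\/} of $c$. It
does not depend on the choice of the $\partial_i$.

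\begin{lem}\label{lem:jets}
Suppose a dense subalgebra $\fa\subseteq\G$ contains the image of a nonzero
differential operator $c:R\to T$. Then for all $\eta\in\G$ and
$b\in\Diff(R,T)$ there exist $\xi_i\in\fa$ and $f,f_i\in R$, $f\ne0$, such that
\[
\ad(\eta)\,b\,f=\sum_i\ad(\xi_i)\,b\,f_i .
\]
\end{lem}

\begin{proof}
Let $\bar\fa$ be the closure of $\Omega\fa$ in $\mathcal OT$. It contains
$c(\mathcal O)$. We first show that $\eta\in\bar\fa$.

Order the monomials in $v$ by degree and then lexicographically. Suppose a
field in $\mathcal OT$ preserves the Cartan structure and has the form
$v^\beta\zeta+\cdots$, where $\zeta\in\mathsf W_m$ and the dots stand for
larger monomials. Then $\zeta\in L$, because the defining equations are linear
over $\Omega[[v]]$. For a fixed $\beta$, those $\zeta$ that come from $\bar\fa$
form an ideal $I_\beta$ of $L$.

Let $e$ be the transversal order of $c$. In the coordinates $u,v$ we have
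$c=\sum_{|\alpha|\le e}c_\alpha\partial_v^\alpha$, where the $c_\alpha$ involve
derivatives in $u$ only. Nonzero elements of $K$ do not vanish at the origin,
so some $c_\alpha$ with $|\alpha|=e$ is nonzero at $v=0$. Take the largest
such $\alpha$. For $h\in\Omega[[u]]$,
\[
c(v^{\alpha+\beta}h)=\frac{(\alpha+\beta)!}{\beta!}\,v^\beta\,
c_\alpha(h)|_{v=0}+\cdots .
\]
Hence $I_\beta\neq0$, so $I_\beta=L$ for every $\beta$. Successive
approximation gives $\eta\in\bar\fa$.

Let $b$ have order less than $j$. The $j$-jet of $\eta$ is a linear combination
of the $j$-jets of some $\xi_i\in\fa$. These jets are defined over $K$, so the
coefficients $f_i$ may be taken in $K$. Put $\xi_0=\eta$, $f_0=-1$. Then
$\sum_i f_i\,q(\xi_i)=0$ for all differential operators $q:KT\to K$ of order at
most $j$. Differentiating these relations, we get
\begin{equation}\label{eq:leibniz}
\sum_i q'(f_i)\,q(\xi_i)=0\quad\text{if}\quad
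\operatorname{ord}q'+\operatorname{ord}q\le j.
\end{equation}
Therefore $\sum_i[\xi_i,b(f_ih)]=0$ for all $h\in K$. It remains to clear
denominators.
\end{proof}

\begin{prop}\label{prop:burnside}
Let $\fa$ be as in Lemma~\ref{lem:jets}, and let $R$ be $\fa$-simple. Then
$\fa\supseteq[\G,\rho(N)]\supseteq\G''$.
\end{prop}

\begin{proof}
Consider the right $R$-module
$\mathcal C=\{c\in\Diff(R,T)\mid c(R)\subseteq\fa\}$.
For $\xi\in\fa$, it is invariant under $c\mapsto\ad(\xi)c$ and $c\mapsto c\xi$.
The difference of these two maps does not increase the order, and it satisfies
the Leibniz rule. Lemma~\ref{lem:proj}, applied to operators of bounded order,
shows that $\Diff(R,T)/\mathcal C$ is torsion-free.

Now Lemma~\ref{lem:jets} implies $\ad(\G)\mathcal C\subseteq\mathcal C$. Thus
$I=\sum_{c\in\mathcal C}c(R)$ is a nonzero ideal of $\G$ contained in $\fa$.
For $n\in N$, put $\rho_n(f)=\rho(fn)$. Then $\ad(\xi)\rho_n\in\mathcal C$ for
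$\xi\in I$. Apply Lemma~\ref{lem:jets} to the subalgebra $I$ and $b=\rho_n$.
It gives $\ad(\eta)\rho_n\in\mathcal C$ for all $\eta\in\G$. The second
inclusion follows from \eqref{eq:rho}.
\end{proof}

The first assertion of the next theorem is essentially known
\cite{Jor1986,Skr1993}.

\begin{thm}\label{thm:converse}
A Lie algebra of Cartan type on $X$ is simple and infinite-dimensional. It is
spanned by the images of finitely many differential operators $R\to T$.
\end{thm}

\begin{proof}
Let $\fa$ be a nonzero ideal of a dense subalgebra $\mathfrak b$ such that
$R\mathfrak b=T$. Then $\fa$ is dense, so $T/R\fa$ is a torsion module. It is
zero by Lemma~\ref{lem:proj}. This applies successively to $\G'$, to $\G''$, and
to any nonzero ideal $\fa$ of $\G''$. The latter contains the image of
\[
\ad(\eta_1)\ad(\eta_2)\ad(\eta_3)\rho_n,\qquad
\eta_1\in\fa,\ \eta_2\in\G',\ \eta_3\in\G .
\]
Some such operator is nonzero, since dense subalgebras have zero centralizers.
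By Proposition~\ref{prop:burnside}, $\fa=\G''=[\G,\rho(N)]$.
Finally, the operators $\ad(\eta)\rho_n$ have order at most two, so they
generate a finitely generated right $R$-module.
\end{proof}

\section{Realizations of formal distribution algebras}\label{sec:real}

In this section, $\g$ is a nonzero perfect Lie algebra spanned by a finite
quasi-local family $F$ on $Y=\Spec A$. Fix an ideal $Q$ that serves all pairs
from $F$; for a local family, take a power of the diagonal ideal. Choose
$f_1,\dots,f_r\in A$ such that the $f_i\otimes1$ generate $(A\otimes A)/Q$ over
$1\otimes A$. We extend $F$ and $Q$ to $\Omega$ without changing notation, and
write $F(J)=\sum_{a\in F}a(J)$ for $J\subseteq A_\Omega$.

A {\em point\/} is a homomorphism $y:A\to\Omega$. Consider the equivalence
relation on points generated by the pairs $(y,y')$ at which $Q$ vanishes.
If $y$ and $y'$ are equivalent then $y(A)$ and $y'(A)$ have the same integral
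closure in $\Omega$. For a local family, equivalent points are equal.

For an ideal $J\subseteq A_\Omega$ of finite codimension, put
\[
J^Q=\{f\in A_\Omega\mid f\otimes1\in Q+A_\Omega\otimes J\}.
\]
This ideal has finite codimension, and each of its zeros is equivalent to a
zero of~$J$. Clearly,
\begin{equation}\label{eq:JQ}
JJ^Q\otimes A_\Omega\subseteq Q+J\otimes J .
\end{equation}

\begin{lem}\label{lem:filtr}
If a subalgebra $\q\subseteq\g_\Omega$ contains $F(J)$, where $J$ has finite
codimension, then $\q_j\supseteq F(J_j)$ for a decreasing sequence of ideals
$J_j$ of finite codimension whose zeros are equivalent to zeros of $J$.
\end{lem}

\begin{proof}
By \eqref{eq:JQ}, $[F(JJ^Q),\g_\Omega]\subseteq[F(J),F(J)]\subseteq\q$. So we
may take $J_0=J$ and $J_{j+1}=J_jJ_j^Q$.
\end{proof}

For $\xi\in\g$, let $\iota(\xi)=(\ad(\xi)c)_{c\in F}\in\Hom(A,\g)^F$. Denote by
$E$ the $A$-module generated by $\iota(\g)$. It is nonzero. By quasi-locality,
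it is generated by the finitely many elements $\iota(a(f_i))$, $a\in F$.

\begin{prop}\label{prop:exist}
Let $y:A\to\Omega$ be a point such that $E\otimes_A\Omega\ne0$. Then $\g$ has a
realization over $\Omega$ with $\p\supseteq F(J)$, where $J$ has finite
codimension and all its zeros are equivalent to $y$.
\end{prop}

\begin{proof}
Let $\mathfrak m\subset A_\Omega$ be the maximal ideal of $y$. Choose a nonzero
linear function $\ell$ on $E_\Omega/E_\Omega\mathfrak m$. Then
$\lambda=\ell\iota$ is a nonzero linear function on $\g_\Omega$.
For $a,b,c\in F$, the Jacobi identity gives
\[
[[a(f),b(h)],c(g)]=[a(f),[b(h),c(g)]]-[b(h),[a(f),c(g)]].
\]
As a function of $f\otimes h\otimes g$, this expression vanishes on the ideal
$Q_{13}Q_{23}$, where the indices refer to the tensor factors.

Put $I=\mathfrak m^Q$. If $f,h\in I$ then
$f\otimes h\otimes1\in Q_{13}Q_{23}+A_\Omega\otimes A_\Omega\otimes\mathfrak m$.
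Hence $\iota([a(f),b(h)])\in E_\Omega\mathfrak m$. We have shown that
$\lambda([F(I),F(I)])=0$. By \eqref{eq:JQ}, the subalgebra
\[
\mathfrak r=\{\xi\in\g_\Omega\mid\lambda([\xi,\g_\Omega])=0\}
\]
contains $F(II^Q)$, so it has finite codimension. It is proper because $\g$ is
perfect. Now apply Lemmas \ref{lem:exist} and~\ref{lem:filtr}.
\end{proof}

For a realization $\theta$, let $J(\theta)$ be the largest ideal of $A_\Omega$
such that $F(J(\theta))\subseteq\p$. It is proper. Its set of zeros is called
the {\em support\/} of $\theta$.

\begin{lem}\label{lem:support}
The ideal $J(\theta)$ has finite codimension, and all points of the support are
equivalent.
\end{lem}

\begin{proof}
The elements $f\in A_\Omega$ such that $a(ff_i)\in\p_1$ for all $a\in F$ and
all $i$ form a subspace of finite codimension. For such $f$ and any
$h\in A_\Omega$, quasi-locality gives
$[a(fh),\g_\Omega]\subseteq\sum_i[a(ff_i),\g_\Omega]\subseteq\p$.
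Since $L_0$ is its own normalizer, $a(fh)\in\p$. Thus $f\in J(\theta)$.

Take the ideals $J_j$ of Lemma~\ref{lem:filtr} for $\q=\p$, and fix an
equivalence class that meets the support. Write $J_j=J_j'J_j''$, where the
zeros of $J_j'$ lie in this class and those of $J_j''$ lie outside it. Put
\[
L'=\bigcap_j\bigl(\theta F(J_j')+L_j\bigr),\qquad
L''=\bigcap_j\bigl(\theta F(J_j'')+L_j\bigr).
\]
As $J_j'+J_j''=A_\Omega$, linear compactness gives $L=L'+L''$. The ideal
$Q+J_j''\otimes A_\Omega+A_\Omega\otimes J_j'$ has no zeros. Hence
$J_j'\otimes J_j''\subseteq Q+J_j\otimes A_\Omega+A_\Omega\otimes J_j$, and
$[F(J_j'),F(J_j'')]\subseteq\p_{j-1}$. It follows that $[L',L'']=0$.

The centralizer of $L''$ is therefore an ideal of $L$ containing $L'$. So
$L'=0$ or $L''=0$, and $J(\theta)$ contains some $J_j'$ or some $J_j''$. The
second option contradicts the choice of the class.
\end{proof}

The {\em field of definition\/} $K\subseteq\Omega$ of $\theta$ is the smallest
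extension of $\Bbbk$ over which $\p$ is defined. It is generated by the
coordinates of the elements of $\g$ in a basis of $\g_\Omega/\p$ chosen
from $\g$. All $\p_j$ and $J(\theta)$ are defined over $K$. Put
$\ft=\g_K/(\p\cap\g_K)$. If $L$ is finite-dimensional then $\ft$ is a $K$-form
of $L$.

Now suppose $\theta_0$ is a realization in a formal Cartan algebra over
$\Omega_0$, and $\theta_0$ is injective on $\g$. Then $\g$ acts by derivations
on the field of fractions $K'$ of $\Omega_0[[x_1,\dots,x_m]]$. Let $\Omega$ be
the algebraic closure of $K'$. The Taylor expansion $f(x)\mapsto f(x+u)$ gives
a homomorphism $\theta$ of $\g_\Omega$ to a formal Cartan algebra $L$ of the
same type over $\Omega$, in the variables $u$. The jets of $\theta(\g)$
specialize at $x=0$ to those of $\theta_0(\g)$. Comparing dimensions, we see
that $\theta$ is a realization. Here $\ft=K\g\subseteq\Der K'$.

The field $K$ is $\g$-invariant. Indeed, if $\xi=\sum h_i\xi_i$ in a basis
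$\xi_i\in\g$ of $\ft$, and $\xi,\zeta\in\g$, then
$\sum\zeta(h_i)\xi_i=[\zeta,\xi]-\sum h_i[\zeta,\xi_i]\in\ft$.
Moreover, $\ft$ acts on $K$ faithfully. For suppose $\eta\in\ft$ annihilates
$K$. Then $\sum h_i\xi_i=0$ with $h_i\in K$, $\xi_i\in\g$ implies
$\sum h_i[\xi_i,\eta]=0$. This says that the linear parts of all elements of
$L_0$ annihilate the vector $\eta\in\Omega^m$, so $\eta=0$. Thus
\begin{equation}\label{eq:DerK}
\g\subseteq\ft=K\g\subseteq\Der K .
\end{equation}

A realization is called {\em generic\/} if it is obtained by this construction,
or if it is injective on $\g$ and $L$ is finite-dimensional. For the rest of the
section, $\theta$ is generic. In both cases, $\g$ is a subalgebra of $\ft$ with
zero centralizer. Fix a point $y$ of the support and put
\[
R=\{f\in K\mid f\text{ is integral over }y(A)\}.
\]
By Lemma~\ref{lem:support}, this ring does not depend on $y$.

\begin{lem}\label{lem:ring}
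The ring $R$ is a finitely generated normal domain with field of fractions $K$,
and $\dim R=\dim y(A)$. The $R$-module $R\g\subseteq\ft$ is finitely generated.
If $F$ is local then $y(A)\subseteq R$, the ring $R$ is finite over $y(A)$, and
the members of $F$ are differential operators $A\to R\g$ relative to $y$.
\end{lem}

\begin{proof}
Let $K_1$ be the field generated by all $y'(A)$ for $y'$ in the support. It is
finitely generated and algebraic over the field of fractions of $y(A)$. The
ideal $J(\theta)$ contains an ideal $J$ of finite codimension defined over
$K_1$. The conjugates of $\p$ under $\Aut(\Omega/K_1)$ are isotropy
subalgebras containing $F(J)$. By Lemma~\ref{lem:goursat}, their number does
not exceed the codimension of $F(J)$. Hence $KK_1$ is finite over $K_1$. In
particular, $K$ is finitely generated.

Let $B=A_K/(J(\theta)\cap A_K)$. Consider the characteristic polynomials of a
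finite set of generators of $A$ acting on $B$. Their coefficients generate a
subalgebra $R_1\subseteq K$. Their roots are the values of the generators at the
points of the support. So $R_1\subseteq R$, and $y(A)$ is integral over $R_1$.
Thus $R$ is the integral closure of $R_1$ in the finite extension $K$ of its
field of fractions. This proves the first assertion.

The image of $R\otimes A$ in $B$ is a finite $R$-module. Every $a\in F$ induces
a $K$-linear map $B\to\ft$, so $R\g$ is finitely generated.

If $F$ is local then the support is the single point $y$, which must be
defined over~$K$. The maps $A_K\to\ft$ induced by $F$ vanish on a power of its
maximal ideal. This is the last assertion.
\end{proof}

\begin{prop}\label{prop:operator}
There is a nonzero differential operator $c:K\to\ft$ such that
$c(R)\subseteq\g$.
\end{prop}

\begin{proof}
Choose a nonzero distribution $a$ in the $A$-module generated by $F$ whose
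annihilator $\mathfrak n$ is prime. The ideal $J(\theta)\cap A$ annihilates
$a$, so $\mathfrak n$ contains $\ker y'$ for some $y'$ in the support. All these
kernels have the same dimension. Put $\bar A=A/\mathfrak n$, and let $k$ be its
field of fractions. The $K$-linear extension of $a$ factors through the
nonzero finite-dimensional algebra $\bar B=B/\mathfrak nB$. By the equality of
dimensions, $\bar A$ embeds into each residue field of $\bar B$. Thus $\bar B$
is a $k$-algebra.

Let $Z$ be the quotient of $\bar B$ by its radical. This is a product of
fields. It is generated by $K$ and $k$, and finite over each of them. By
separability, there is a section $s:Z\to\bar B$ which is a homomorphism of
$k$-algebras. For $f\in K$, the element $s(f)-f$ lies in the radical. So the
composition $Z\to\bar B\to\ft$ is a differential operator between
$K$-modules, and it extends $a$. Let $\mathcal N$ be the space of all
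differential operators between the $K$-modules $Z$ and $\ft$, and put
\[
\mathcal L=\{w\in\mathcal N\mid w(\bar A)\subseteq\g\}.
\]
Then $\mathcal N$ is a left $\g$-module and a right $Z$-module. The subspace
$\mathcal L$ is nonzero and invariant under $\g$ and $\bar A$. We claim that
$\mathcal Lk$ contains a nonzero $Z$-submodule.

Put $\mathcal D=\Diff(K,\ft)$. The algebra $\g_K$ acts on it by
$(f\otimes\xi)c=\ad(\xi)cf$. Filter $\mathcal D$ by the transversal order, or by
the usual order if $L$ is finite-dimensional. By \eqref{eq:transv}, each
quotient of the filtration is a direct sum of copies of its lowest term.
On these quotients, $\g$ annihilates no nonzero element, since its centralizer
in $\ft$ is zero. On the other hand, each element is annihilated by
$\p_j\cap\g_K$ for large $j$. This follows from \eqref{eq:leibniz} with
derivatives along $\ft$, and is obvious if $L$ is finite-dimensional.

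The trace $Z\to K$ identifies $\mathcal N$ with $\mathcal D\otimes_KZ$. Embed $k$
into $\Omega$. Then
\[
\mathcal N\otimes_k\Omega=\bigoplus_\sigma\mathcal D\otimes_{K,\sigma}\Omega,
\]
where $\sigma$ runs over the $k$-homomorphisms $Z\to\Omega$. These have distinct
restrictions to $K$, so the conjugate isotropy subalgebras $\p^\sigma$ are
distinct.

Take a nonzero $w=\sum w_\sigma$ in $\mathcal Lk\otimes_k\Omega$, with
$w_\tau\ne0$. Choose $j$ such that $\p_j^\sigma$ annihilates the leading term of
$w_\sigma$ for every $\sigma$. Choose $\eta\in\g$ which does not annihilate the
leading term of $w_\tau$. By Lemma~\ref{lem:goursat}, there is
$\xi\in\eta+\p_j^\tau$ lying in $\p_j^\sigma$ for all $\sigma\ne\tau$. The
$\tau$-component of $\xi w$ is nonzero, and the other components have moved
down in the filtration. After finitely many steps, we get a nonzero element of
$\mathcal Lk\otimes_k\Omega$ in a single summand. It spans a $Z$-invariant line.
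The largest $Z$-submodule of $\mathcal Lk$ is defined by finitely many
$k$-linear conditions $wz_i\in\mathcal Lk$, so it is nonzero, as claimed.

Take $w\ne0$ in this submodule. The integral closure $\tilde A$ of $\bar A$ in
$Z$ is a finite $\bar A$-module. It contains $R$ and spans $Z$ over $K$.
Clearing denominators, we find $0\ne h\in\bar A$ with
$w(h\tilde A)\subseteq\g$. For a suitable $z\in\tilde A$, the operator
$c(f)=w(hzf)$, $f\in K$, is nonzero.
\end{proof}

\begin{lem}\label{lem:invariant}
If $L$ is infinite-dimensional then $\g\subseteq\Der R$.
\end{lem}

\begin{proof}
Let $c$ be the operator of Proposition~\ref{prop:operator}, of order $e$.
Denote by $\sigma(f)\in\ft$ the value of its principal symbol at $df$. For
$\xi\in\g$, the operator $\ad(\xi)^nc$ maps $R$ to $\g$. Take its $(e+n)$-fold
commutator with $f\in R$ and apply it to $1$. We obtain
\[
\xi(f)^n\sigma(f)\in R\g,\qquad n\ge0.
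\]
The module $R\g$ is finitely generated and $R$ is normal. Hence $\xi(f)\in R$
whenever $\sigma(f)\ne0$. Such $f$ span $R$, because $\sigma$ is a nonzero
polynomial map.
\end{proof}

\section{Simple algebras spanned by finitely many distributions}

\begin{thm}\label{thm:main}
Let $\g$ be an infinite-dimensional simple Lie algebra.
\begin{itemize}
\item[(i)] If $\g$ is spanned by a finite quasi-local family on $Y$ then $\g$ is
a Lie algebra of Cartan type on a variety $X$ with $\dim X\le\dim Y$.
\item[(ii)] The algebra $\g$ is spanned by a finite local family on $Y$ if and
only if it is of Cartan type on a variety $X$ that admits a finite morphism to
$Y$. Every such family consists of differential operators $A\to T$ relative to
such a morphism.
\end{itemize}
\end{thm}

\begin{proof}
Apply Proposition~\ref{prop:exist} to a closed point in the support of $E$,
with $\Omega=\Bbbk$. The resulting realization is injective, so its target is
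a formal Cartan algebra. Pass to the generic realization, and let $K$, $R$, $c$
be as in Section~\ref{sec:real}. Put $X=\Spec R$ and $T=R\g$. By
Lemma~\ref{lem:invariant}, $T$ is a subalgebra of $\Der R$.

Suppose $I$ is a nonzero $\g$-invariant ideal of $R$, and let $e$ be the order
of $c$. For every $n$, the ideal $\{\xi\in\g\mid\xi(R)\subseteq I^n\}$ of $\g$
contains the nonzero space $c(I^{n+e})$, since $c(I^{n+e})\subseteq I^nT$.
Hence $0\ne\g(R)\subseteq\bigcap_nI^n$, and $I=R$ by Krull's theorem. So $R$ is
$\g$-simple, and $T$ is a minimal foliation.

Next, we transfer the formal structure from $K'\g$ to $T$. As in
\cite{Skr2008}, we use the linear isotropy algebra, that is, the image of $\p$
in $\mathfrak{gl}(\g_\Omega/\p)$. It is defined over $K$. In type
$\mathsf W$, there is nothing to do.

In type $\mathsf S$, we have $\dv(f\xi)=\xi(f)$ for $\xi\in\g$. So the
divergence maps $T$ to $R$.

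In type $\mathsf H$, the form $\omega$ spans the space of skew forms
annihilated by the linear isotropy algebra. Its restriction to $\ft$ is thus
proportional to a $K$-valued form. Hence the $R$-module $P\subseteq K'$ spanned
by $\omega(\g,\g)$ has rank one. It is finitely generated and $T$-invariant, so
it is invertible by Lemma~\ref{lem:proj}. The cokernel of $T\to\Hom_R(T,P)$ is a
torsion module with an action of $\g$. It is zero by the same lemma.

In type $\mathsf K$, the contact hyperplane is the only invariant hyperplane,
so it is defined over $K$. Let $T_0$ be its intersection with $T$. As above,
Lemma~\ref{lem:proj} shows that $T/T_0$ is invertible and the bracket
$\Lambda^2T_0\to T/T_0$ is nondegenerate.

Thus $\g\subseteq\G$ for a Cartan structure on $T$. The Taylor expansion
$R_\Omega\to\Omega[[u]]$ commutes with $T$ and identifies $\Omega[[u]]$ with the
ring of functions on the generic leaf. So $\g$ is dense in the sense of
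Section~\ref{sec:cartan}. By Proposition~\ref{prop:burnside},
$\g\supseteq\G''$. Since $\g=\g''$, we have $\g=\G''$. Together with
Lemma~\ref{lem:ring}, this proves (i), the necessity in (ii), and the
description of the families.

Conversely, let $y:A\to R$ be finite, $R=\sum_jy(A)r_j$, and let $c_i$ be the
operators of Theorem~\ref{thm:converse}. The distributions
$f\mapsto c_i(y(f)r_j)$ span $\G''$. The commutator of two differential
operators $A\to T$ is a bidifferential operator, so it vanishes on a power of
the diagonal ideal.
\end{proof}

\begin{cor}
The infinite-dimensional simple Lie algebras spanned by finitely many
quasi-local distributions on $(\Bbbk^*)^n$ are exactly the algebras of Cartan
type on varieties of dimension at most $n$.
\end{cor}

\begin{proof}
A variety of dimension at most $n$ has a finite morphism to $\Spec A_0$, where
$A_0=\Bbbk[t_1+t_1^{-1},\dots,t_n+t_n^{-1}]$. Take a finite local spanning
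family on $\Spec A_0$ and compose it with the trace
$\Bbbk[t_1^{\pm1},\dots,t_n^{\pm1}]\to A_0$. The new family spans the same
algebra. It is quasi-local, with $Q$ generated by a power of the diagonal
ideal of~$A_0$.
\end{proof}

\section{Formal distribution algebras in one variable}

We begin with Kac's problem for spanning families.

\begin{cor}\label{cor:kac}
Let $(\g,F)$ be a simple formal distribution Lie algebra on the punctured line,
spanned by a finite local family $F$. Then one of the following holds.
\begin{itemize}
\item[(i)] The pair is equivalent to one with a finite-dimensional simple Lie
algebra $\mathfrak s$. In this case, $\Con(\g,F)$ embeds into
$\Cur\mathfrak s$, so it is finite.
\item[(ii)] The pair is equivalent to $(\Vect X,F)$, where $X$ is a smooth
affine curve with a finite morphism $t:X\to\mathbb A^1\setminus\{0\}$, and the
members of $F$ have the form $f\mapsto\sum_jf^{(j)}(t)\xi_j$ with
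$\xi_j\in\Vect X$.
\end{itemize}
Every finite spanning family of the form \textup{(ii)} gives a simple pair.
\end{cor}

\begin{proof}
The ideal $[\g,\g]$ contains the values of a nonzero product $a\oo{j}b$, so $\g$
is perfect. Choose $\xi_1,\dots,\xi_s$ such that the $\iota(\xi_i)$ generate
$E$. An ideal containing all $\xi_i$ contains $[\g,\g]=\g$. By Zorn's lemma,
$\g$ has a maximal ideal. It is irregular, so we may assume that $\g$ is simple.

If $\dim\g=\infty$, use Theorem~\ref{thm:main} and Example~\ref{ex:dimone}.
Otherwise, apply Lemma~\ref{lem:support} to the identity realization. It shows
that $F$ is supported at one point, and the $\mathfrak s$-valued distributions
supported at a point form $\Cur\mathfrak s$. The last assertion holds because
$\Vect X$ is simple.
\end{proof}

Case (i) is the one covered by \cite{DK1998}.

\begin{rem}
A curve $X$ occurs in (ii) if and only if its set of points at infinity is
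exactly the support of a principal divisor. The affine line does not occur. An
elliptic curve without two points occurs if and only if their difference is a
torsion point.
\end{rem}

The twisted loop algebras, which are also mentioned in \cite{Kac1997}, are
simple only as graded algebras. The next theorem includes them. Two Lie
algebras are {\em commensurable\/} if they have isomorphic subalgebras of finite
codimension.

\begin{thm}\label{thm:ji}
Let $\g$ be an infinite-dimensional perfect Lie algebra whose nonzero ideals
have finite codimension. Suppose $\g$ is spanned by a finite quasi-local family
on $Y$, $\dim Y=1$. Then either $\g\simeq\Vect X$, or $\g$ is commensurable with
$(\mathfrak s\otimes\Bbbk[X])^\Gamma$. Here $X$ is a smooth affine curve,
$\mathfrak s$ is a finite-dimensional simple Lie algebra, and $\Gamma$ is a
group of diagram automorphisms of $\mathfrak s$ acting faithfully on $X$.
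\end{thm}

\begin{proof}
Since $\g$ is perfect, its center has infinite codimension. So $E$ is
infinite-dimensional, and Proposition~\ref{prop:exist} applies to a point $y$
with $\dim y(A)=1$. Let $\theta:\g_\Omega\to L$ be the resulting realization.

Suppose $\dim L=\infty$. Then $\theta$ is injective on $\g$. Pass to the
generic realization. By \eqref{eq:DerK} and Lemmas \ref{lem:ring}
and~\ref{lem:invariant}, $\g$ is a dense subalgebra of $\Vect X$ for a smooth
curve $X=\Spec R$. If all elements of $\g$ vanish at a point to order at least
$n\ge1$ then their commutators vanish to order at least $n+1$. As $\g$ is
perfect, it has no common zeros, so $R$ is $\g$-simple. Propositions
\ref{prop:operator} and~\ref{prop:burnside} give $\g=\Vect X$.

Suppose $\dim L<\infty$. It suffices to prove the assertion for $\theta(\g)$,
since this image is then infinite-dimensional and the kernel is zero. So we may
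assume that $\theta$ is generic. Then $\dim R=1$. Let $\partial$ be a nonzero
derivation of $K$. Let $e$ be the least order of a nonzero operator
$c=\sigma\partial^e+\cdots$ with $c(R)\subseteq\g$. The leading coefficients
$\sigma$ of such operators span an ideal of $\ft$, hence all of $\ft$.

Assume $e>0$. If $\sum h_i\xi_i=0$ with $h_i\in R$, $\xi_i\in\g$, then
\[
\sum_i\ad(\xi_i)\,c\,h_i=e\Bigl[\sum_i\partial(h_i)\xi_i,\ \sigma\Bigr]
\partial^{e-1}+\cdots .
\]
This operator is zero by minimality, so $\sum\partial(h_i)\xi_i=0$. It follows
that the coordinates generating $K$ are annihilated by $\partial$, a
contradiction.

Thus $e=0$, and $\g$ contains an $R$-submodule that spans $\ft$. So $\g$ has
finite codimension in the lattice $R\g$. By the theorems of Tsen and Steinberg
\cite[II.3.3, III.2]{Serre}, every absolutely simple Lie algebra over $K$ is
quasi-split. That is, $\ft\simeq(\mathfrak s\otimes\tilde K)^\Gamma$ for a
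Galois extension $\tilde K/K$ whose group $\Gamma$ acts faithfully by diagram
automorphisms. Let $\Bbbk[X]$ be the integral closure of $R$ in $\tilde K$. Then
$(\mathfrak s\otimes\Bbbk[X])^\Gamma$ is another $R$-lattice in $\ft$. Its
intersection with $\g$ has finite codimension in both algebras.
\end{proof}

Finally, we drop the spanning condition. Let $A=\Bbbk[t,t^{-1}]$. Call a local
family {\em nondegenerate\/} if some member has infinite-dimensional image. This
excludes Example~\ref{ex:delta}. If a finite-dimensional space $V$ generates
$\g$, let $V^n$ be the span of commutators of length at most $n$ in $V$. Recall
that $\GK\g=\limsup_n\log_n\dim V^n$.

We need the quadratic form of Dong's lemma, which is due to Roitman
\cite{Roi2002}. We include a short proof.

\begin{lem}\label{lem:dong}
Suppose $(z-w)^N[c_i(z),c_j(w)]=0$ for $1\le i,j\le l$. Then
$(z_1-z_l)^{Nl(l-1)/2}$ annihilates
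$[c_1(z_1),[c_2(z_2),\dots,[c_{l-1}(z_{l-1}),c_l(z_l)]\dots]]$.
\end{lem}

\begin{proof}
Consider the complete graph on $\{1,\dots,l\}$ with each edge repeated $N$
times. For a set of edges $S$, let $p_S$ be the product of the corresponding
differences $z_i-z_j$. Suppose the removal of $S$ disconnects the graph into two
parts. After multiplication by $p_S$, the series from one part commute with those
from the other in $U(\g)$. So $p_S$ annihilates the commutator. If the graph
stays connected then $(z_1-z_l)p_S$ is a linear combination of the $p_{S'}$ with
$|S'|=|S|+1$. Start with $S=\emptyset$ and repeat this $Nl(l-1)/2$ times.
\end{proof}

\begin{thm}\label{thm:growth}
Let $\g$ be a finitely generated simple Lie algebra generated by a
nondegenerate local family on the punctured line. If $\GK\g<3/2$ then
$\g\simeq\Vect X$ for a smooth affine curve $X$.
\end{thm}

\begin{proof}
We may assume the family $F$ is finite. Let $D$ be the ring of differential
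operators on $A$. It acts on $\Hom(A,\g)$ from the right and commutes with
$\ad\g$. Let $M$ be the $(\g,D)$-submodule generated by $\ad(\g)F$. It is
finitely generated. By \eqref{eq:ope} and Dong's lemma, the family $M\cup F$ is
local. The values of $M$ span a nonzero ideal, hence all of $\g$.

The $A$-module $M$ is torsion-free. Otherwise, the values of its torsion part
would also span $\g$. Then $\g$ would be generated by finitely many $u\in M$
with $uh=0$ for some $0\ne h\in A$. By locality, the values of $ah^n$ would be
central for $a\in F$ and large $n$. So $ah^n=0$, which contradicts
nondegeneracy.

Choose a finite set $C\subset M$ that generates both the algebra $\g$ and the
$(\g,D)$-module $M$. Let $V$ be a generating space spanned by finitely many
values of $C$.

\smallskip
{\em Step 1: $c(t^n)\in V^{O(|n|)}$ for $c\in C$ as $|n|\to\infty$.}
Since $\g$ is perfect, $M$ is spanned by $\ad(\g)M$. By \eqref{eq:ope}, every
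$c\in C$ is therefore a right $D$-linear combination of products
$c_1\oo{j_1}(\cdots(c_{l-1}\oo{j_{l-1}}c_l)\cdots)$ with $c_i\in C$ and
$2\le l\le l_0$. Formula \eqref{eq:ope} also gives
\[
\sum_i(-1)^{j-i}\binom ji[a(t^{p+i}),b(t^{q+j-i})]
=\sum_{s\ge0}\binom ps(a\oo{j+s}b)(t^{p+q-s}).
\]
By descending induction on $j$, the element $(a\oo{j}b)(t^{p+q})$ is a linear
combination of commutators $[a(t^{p'}),b(t^{q'})]$ with bounded $p'-p$ and
$q'-q$. So $c(t^n)$ is a linear combination of commutators of $l$ elements
$c_i(t^{n_i})$, where $2\le l\le l_0$ and $|n_i-n/l|\le\kappa$ for a constant
$\kappa$.

For real $n$, let $\varphi(n)$ be the least integer such that
$V^{\varphi(n)}$ contains all $c(t^i)$ with $c\in C$, $|i|\le n$. Then
\[
\varphi(n)\le\max_{2\le l\le l_0}l\,\varphi(n/l+\kappa).
\]
Induction gives $\varphi(n)\le\kappa_1(n-2\kappa)$ for $n\ge2\kappa+1$ and a
large constant $\kappa_1$.

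\smallskip
{\em Step 2: $M$ has finite rank over the Ore domain $D$.}
Assume the contrary. Then the rank of the $D$-span of
$\{\ad(V)^iC\mid i\le j\}$ strictly increases with $j$. So this set contains
$D$-independent elements $u_1,\dots,u_j$. By Lemma~\ref{lem:dong}, they are
local with $C$ of order $N=\kappa_2j^2$, where $\kappa_2$ does not depend on $j$.

The map $\iota(\xi)=(\ad(\xi)c)_{c\in C}$ embeds $\g$ into
$M^C\otimes_A\Bbbk(t)$. By \eqref{eq:ope}, the map
$(h_1,\dots,h_j)\mapsto\iota(\sum u_i(h_i))$ is given by a finite matrix of
differential operators of order less than $N$ with rational coefficients. Its
columns are right independent, since the $u_i$ are. Hence it has $j$ left
independent rows. The quotient of $\Bbbk(t)[d/dt]^j$ by the left submodule
generated by these rows has dimension at most $jN$ over $\Bbbk(t)$, as one sees
by counting operators of bounded order. So the kernel of our map has dimension
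at most $jN$.

It follows that the elements $u_i(t^n)$, $0\le n<2N$, span a space of dimension
at least $jN=\kappa_2j^3$. By Step~1, they lie in $V^{O(j^2)}$. Thus
$\GK\g\ge3/2$, a contradiction.

\smallskip
{\em Step 3: $\g$ embeds densely into $\mathsf W_1$ over some $\Omega$.}
For $u\in M$, let $E(u)$ be the $\Bbbk(t)$-span of $\iota(u(A))$. It is
finite-dimensional by \eqref{eq:ope}. Also $E(ud)=E(u)$ for $0\ne d\in D$,
because $\Bbbk(t)[d/dt]$ has no zero divisors. By Step~2, $\iota(\g)$ spans a
finite-dimensional space over $\Bbbk(t)$. So the stabilizer of the vector
$(c)_{c\in C}$ is a proper subalgebra of finite codimension in $\g_{\Bbbk(t)}$.
By Lemma~\ref{lem:exist}, there is a realization $\g_\Omega\to L$. It is
injective on $\g$.

If $L$ were finite-dimensional, $\g$ would embed into matrices over a finitely
generated commutative algebra. Then $\g$ would have a nonzero
finite-dimensional quotient, which is impossible. So $L$ is a formal Cartan
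algebra in $m$ variables. In the standard grading, the positive part of its
polynomial subalgebra is generated in degrees one and two \cite{Kac1968}. By
density, the generators are the lowest terms of elements of some $\Omega V^s$.
Hence $\dim V^{sn}$ is at least the total dimension of the components of
degrees $1,\dots,n$, which grows as $n^m$. Therefore $m=1$.

\smallskip
{\em Step 4: $\g$ is spanned by a finite local family on the affine line.}
We use the Wronskian identity, as in \cite{Raz1994}; see also \cite{Mat2026}.
For $\xi_i=g_i(u)\,d/du$,
\[
\sum_{\pi\in S_3}\operatorname{sgn}(\pi)
\ad(\xi_{\pi(1)})\ad(\xi_{\pi(2)})\ad(\xi_{\pi(3)})
=-2\det\bigl(g_j^{(i-1)}\bigr)_{i,j=1}^3 ,
\]
where the right-hand side acts by multiplication. Let $B\subseteq\Omega[[u]]$ be
the $\Bbbk$-algebra generated by these determinants for $\xi_i\in\g$. Then
$B\g\subseteq\g$ and $\g(B)\subseteq B$. By density, $B$ contains a nonconstant
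series $w$. Each element of $B$ maps $V^n$ to $V^{n+O(1)}$. Since $\GK\g<2$, the
transcendence degree of $B$ is one.

Let $\zeta_1,\dots,\zeta_r$ generate $\g$. The field
$K=\Bbbk(w,\zeta_1(w),\dots,\zeta_r(w))$ is finite over $\Bbbk(w)$, so
$\g\subseteq\Der K$. Also $B\subseteq K$, because $h=(h\xi)(w)/\xi(w)$ for
$\xi\ne0$. All elements of $\g$ are regular outside a finite set of places of
$K$. The same holds for $B$, as $h^n\xi\in\g$ for all $n$. Choose $h_0\in B$
with a pole at each place where some element of $B$ has one. Then $B$ is a
finite $\Bbbk[h_0]$-module.

The elements $\xi(h)\eta=\eta(h)\xi$, where $\xi,\eta\in\g$ and $h\in B$, span a
nonzero ideal of $\g$. So all $\zeta_l$ lie in the span of finitely many
elements $\xi_i(h_i)\eta_i$. For $\zeta\in\g$, we have
\[
[\zeta,\xi(h)\eta]=\zeta(\xi(h))\,\eta+[\zeta,\eta](h)\,\xi .
\]
Hence $\g=\sum_l[\g,\zeta_l]\subseteq\sum_i(B\xi_i+B\eta_i)$, and $\g$ is a
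finite $\Bbbk[h_0]$-module. The distributions $f\mapsto f(h_0)\xi$ on the affine
line form a local family, and finitely many of them span $\g$. It remains to
apply Theorem~\ref{thm:main} and Example~\ref{ex:dimone}.
\end{proof}

\end{document}
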